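\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hidelinks]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\pe}{\mathsf{E}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{assu}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\title{Breaking the Square-Root Barrier for Two-Stage Distributionally Robust Conic Linear Programming over Euclidean Wasserstein Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies how well two-stage distributionally robust programs with $k$ unconstrained uncertain parameters can be approximated when the 1-Wasserstein ball is built on the Euclidean norm. The obstacle is the maximization of a norm over the dual region of the recourse problem. For that task the ratio $\sqrt{k/\log k}$ is optimal in the oracle model, and no better ratio was known for general explicit polytopes. We show that, for linear and second-order cone recourse of size $m$, a single semidefinite program is conservative by at most a factor $O((k\log m)^{1/4})$ in the radius. For linear recourse, the factor drops to $(1+\sqrt{8k\ln(m+1)/\tau})^{1/2}$ at level $\tau$ of the reformulation-linearization hierarchy, and a cutting-plane algorithm extends the fourth-root guarantee to Wasserstein balls of every order. Under the randomized exponential time hypothesis, the exponent $1/4$ cannot be improved.
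\end{abstract}

\section{Introduction}\label{sec:intro}
In \emph{two-stage distributionally robust optimization} (TSDRO), a decision $x\in\mb R^{n_x}$ is fixed first. A random vector $\tilde\xi\in\mb R^k$ is then observed, and a recourse decision $y$ repairs the plan at a cost. The law of $\tilde\xi$ is known only through samples, so $x$ is judged by the worst distribution in a Wasserstein ball around them.

The ball depends on a norm on $\mb R^k$, and the choice matters. In the facility location experiments of Byeon, Fang, and Kim \cite{BFK}, the $l_2$-norm gave better out-of-sample decisions than the $l_1$-norm but took longer to solve. The contrast is sharpest when the support is unconstrained: the $l_1$ model then has an exact tractable reformulation, while the $l_2$ model is NP-hard. In that setting, we determine how much conservatism is needed to make the $l_2$ model tractable.

\subsection{Problem statement}\label{sec:problem}
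We consider the model of \cite{BFK},
\begin{equation}\label{prob:TSDRO}
\min_{x\in\mc X}\ c^Tx+v_\epsilon(x),\qquad v_\epsilon(x):=\sup_{\mb P\in\mc P_\epsilon}\mb E_{\mb P}[Z(x,\tilde\xi)],
\end{equation}
with the recourse cost
\begin{equation}\label{prob:second}
Z(x,\xi):=\inf_{y\in\mc K_y}\{q^Ty: Wy\ge h(x)+T(x)\xi\}.
\end{equation}
Here $\mc X$ is a mixed-integer conic set, $\mc K_y$ is a product of proper cones, and $h$ and $T$ are affine in $x$. Given samples $\zeta^1,\dots,\zeta^N$ and an order $r\in[1,\infty]$, let $\mc P^r_\epsilon$ be the set of distributions on a support $\Xi$ whose $r$-Wasserstein distance from the empirical distribution is at most $\epsilon>0$. The distance is built on the $l_p$-norm, and $v^r_\epsilon$ is the corresponding worst-case expectation. Unless stated otherwise, $r=1$, $p=2$, and $\Xi=\mb R^k$, and we drop the superscript $r=1$.

We call $\hat v$ an \emph{$\alpha$-approximation} if
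\begin{equation}\label{eq:sandwich}
v_\epsilon(x)\le\hat v(x)\le v_{\alpha\epsilon}(x)\qquad\forall x\in\mc X.
\end{equation}
Minimizing $c^Tx+\hat v(x)$ then gives a cost certificate that is valid for the radius $\epsilon$ and is no worse than the optimal value for the radius $\alpha\epsilon$. The $l_1$ model with radius $\sqrt k\,\epsilon$ is a $\sqrt k$-approximation. The question is how much smaller $\alpha$ can be.

\subsection{Related literature}\label{sec:literature}
For unconstrained support, $v_\epsilon(x)$ is the sample average cost plus $\epsilon$ times the maximum of a dual norm over a convex set \cite{EK,HK,BFK}. The maximization is tractable for $p=1$ and NP-hard for $p=2$ \cite{BGKL,HK,WYSZ}. The exact methods of \cite{DMM,BFK} accordingly solve nonconvex subproblems. Copositive reformulations and their semidefinite restrictions have been developed for two-stage problems \cite{HK,XB} and for enclosing ellipsoids \cite{MH}. Our reformulation belongs to this family. It uses products of constraints as in \cite{Han,ST}, and Kronecker products of conic constraints as in \cite{Ans}. What we add is a worst-case guarantee.

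Maximizing the Euclidean norm over a convex set in $\mb R^k$ is a classical problem of computational convexity. Brieden et al.\ \cite{BGKKLS} gave a polynomial-time $O(\sqrt{k/\log k})$-approximation and proved it optimal, even for randomized algorithms, when the set is accessed through an oracle. For polytopes given by inequalities, constant factors are NP-hard \cite{Bri}. Parameterized hardness, also for Lipschitz constants of input convex neural networks, is shown in \cite{Das,DJ}.

Better ratios are known under structural assumptions. If the $m$ inequalities are centrally symmetric, the ratio is $O(\sqrt{\log m})$ \cite{NRT}. The closest result to ours is that of Ben-Tal, El Housni, and Goyal \cite{BEG}. They obtain a fourth-root ratio for two-stage robust problems whose right-hand side ranges over the nonnegative part of a ball. Their argument dominates that set by a simplex and relies on monotonicity of the recourse cost in each uncertain parameter. General constraint uncertainty has neither symmetry nor monotonicity. To our knowledge, nothing better than the oracle ratio was available for it.

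\subsection{Contributions}\label{sec:contributions}
We show that an explicit description of the recourse problem halves the exponent of the oracle model.
\begin{itemize}
\item \emph{Reformulation.} One polynomial-size semidefinite constraint system gives an $O((k\log m)^{1/4})$-approximation of \eqref{prob:TSDRO} for linear and second-order cone recourse of size $m$. With semidefinite blocks of order at most $b$, the factor is $O((k(b+\log m))^{1/4})$ (Theorems \ref{theo:main} and \ref{theo:reform}). The same analysis approximates the Euclidean radius and diameter of any explicit polytope, or projection of one, by linear programming. It also beats the oracle exponent for every $1<p<2$ (Proposition \ref{prop:lp}).
\item \emph{Convergence rate.} For linear recourse, level $\tau$ of the reformulation-linearization hierarchy has the factor $(1+\sqrt{8k\ln(m+1)/\tau})^{1/2}$ (Theorem \ref{theo:hier}). No condition number appears, and the size of the recourse problem enters only through its logarithm.
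\item \emph{Algorithm.} For linear recourse, a cutting-plane algorithm whose separation step solves only linear programs attains the fourth-root guarantee for every order $r\in[1,\infty]$ (Theorem \ref{theo:algo}). This includes two-stage robust optimization over an ellipsoid.
\item \emph{Optimality.} Our analysis is tight up to logarithms already for $m=2k$ (Example \ref{exam:gap}). Under the randomized exponential time hypothesis, no polynomial-time algorithm achieves $k^{1/4-\delta}\,\mathrm{polylog}(m)$ (Theorem \ref{theo:hard}).
\end{itemize}
The unconstrained support is essential: on the nonnegative orthant, the exponent $1/2$ cannot be beaten (Proposition \ref{prop:orthant}).

\subsection{Notation and organization of the paper}\label{sec:notation}
We write $[n]=\{1,\dots,n\}$, $\|\cdot\|$ for the Euclidean norm, and $p^*=p/(p-1)$. The Kronecker product is $\otimes$, the trace inner product is $\langle\cdot,\cdot\rangle$, and $\mathbf 1$ is the all-ones vector. For $\omega\in\mb R^d$ we set $\bar\omega=(1,\omega)$. A \emph{sign vector} is a uniformly random element of $\{\pm1\}^k$.

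Section \ref{sec:prelim} states the assumptions. Section \ref{sec:properties} derives the reformulation and its guarantees, Section \ref{sec:algo} gives the algorithm, and Section \ref{sec:lower} proves the lower bounds. Section \ref{sec:conclusion} concludes.

\section{Preliminaries and assumptions}\label{sec:prelim}
Let $\Pi=\{\pi\ge0: q-W^T\pi\in\mc K_y^*\}$ be the dual feasible region of \eqref{prob:second}.

\begin{assu}\label{assu:main}
(i) $Z(x,\xi)=\max_{\pi\in\Pi}\pi^T(h(x)+T(x)\xi)$ for all $x$ and $\xi$.

(ii) $\Pi=\{D\bar\omega:\omega\in\Omega\}$ for a given matrix $D$ and a compact set
\[
\Omega=\{\omega\in\mb R^d: S_a(\omega)\succeq0,\ a\in[m]\},
\]
where each $S_a$ is a symmetric matrix of order at most $b$ that is affine in $\omega$. Some $\omega$ makes every $S_a(\omega)$ positive definite.
\end{assu}

When $\mc K_y$ is a product of orthants, second-order cones, and semidefinite cones, this follows from complete recourse and strict dual feasibility, as assumed in \cite{BFK}. Linear recourse has $b=1$, and strict feasibility is obtained by eliminating implicit equalities. Second-order cones of any dimension have $b=2$. Indeed, $\|u\|\le t$ holds exactly when some $w$ satisfies $\sum_jw_j\le t$ and $\left(\begin{smallmatrix}w_j&u_j\\u_j&t\end{smallmatrix}\right)\succeq0$ for all $j$.

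We set $S_0\equiv1$. A \emph{slack} is an affine function $s(\omega)=u^TS_a(\omega)u$ with $0\le a\le m$. Semidefinite duality gives the following form of the Farkas lemma:
\begin{equation}\label{eq:farkas}
\text{every affine function that is nonnegative on $\Omega$ is a finite sum of slacks.}
\end{equation}
For $b=1$, statement \eqref{eq:farkas} holds on every nonempty polytope, strictly feasible or not.

\begin{prop}[\cite{EK,HK,BFK}]\label{prop:known}
For $r=1$ and $\Xi=\mb R^k$,
\[
v_\epsilon(x)=\frac1N\sum_{i\in[N]}Z(x,\zeta^i)+\epsilon L_p(x),\qquad L_p(x):=\max_{\pi\in\Pi}\|T(x)^T\pi\|_{p^*}.
\]
The epigraph of $L_1$ has a conic representation of polynomial size.
\end{prop}

We also use a standard selection inequality (cf.\ \cite{RZ}). Its proof is in Appendix \ref{app}.

\begin{lemm}\label{lemm:select}
Let $y_1,\dots,y_J\in\mb R^k$, let $g$ be a sign vector, and let $i\in[J]$ be a random index that may depend on $g$. Then $(\mb E[g^Ty_i])^2\le2\ln J\cdot\mb E\|y_i\|^2$. In particular,
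$\mb E\max_j|g^Ty_j|\le\sqrt{2\ln(2J)}\,\max_j\|y_j\|$.
\end{lemm}

\section{Tractable bounds on the worst-case expectation}\label{sec:properties}
By Proposition \ref{prop:known}, it suffices to bound $L_2(x)$. Fix an affine map $z:\mb R^d\to\mb R^k$ and let
\[
\rho:=\max_{\omega\in\Omega}\|z(\omega)\|.
\]
The choice $z(\omega)=T(x)^TD\bar\omega$ gives $\rho=L_2(x)$.

\subsection{A fourth-root bound for products of constraints}\label{sec:key}
Let $\mc M$ be the set of linear functionals $\pe$ on polynomials of degree at most two in $\omega$ that satisfy
\begin{equation}\label{eq:moment}
\pe[1]=1,\qquad \pe[S_a\otimes S_{a'}]\succeq0\quad(0\le a,a'\le m).
\end{equation}
Define $U:=\sup_{\pe\in\mc M}\pe[\|z\|^2]$. This is a semidefinite program, and it is a linear program when $b=1$. Evaluation at any point of $\Omega$ belongs to $\mc M$, so $U\ge\rho^2$.

A functional in $\mc M$ need not come from a distribution on $\Omega$. It can nevertheless be conditioned on a slack, and the result is a true point of $\Omega$.

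\begin{lemm}\label{lemm:cond}
Let $\pe\in\mc M$ and let $s$ be a slack. Then $\pe[s]\ge0$. If $\pe[s]>0$, then $\omega_s:=\pe[s\omega]/\pe[s]$ lies in $\Omega$. If $\pe[s]=0$, then $\pe[sf]=0$ for every affine function $f$.
\end{lemm}
\begin{proof}
Let $s=u^TS_au$. For every $a'$ we have $\pe[sS_{a'}]=(u\otimes I)^T\pe[S_a\otimes S_{a'}](u\otimes I)\succeq0$. The case $a'=0$ gives $\pe[s]\ge0$. If $\pe[s]>0$, then $S_{a'}(\omega_s)=\pe[sS_{a'}]/\pe[s]\succeq0$ for all $a'$. If $\pe[s]=0$, the same inequalities say that $\pe[s\omega]$ is a recession direction of the compact set $\Omega$. Hence $\pe[s\omega]=0$.
\end{proof}

For $g\in\mb R^k$, define
\[
w(g):=\max_{\omega\in\Omega}|g^Tz(\omega)|,\qquad \nu(g):=\sup\{|g^Tz(\omega_s)|: s\text{ a slack},\ \pe[s]>0\}.
\]
Clearly $\nu(g)\le w(g)$. The point of the next lemma is that one of its two factors ranges over the conditional points only.

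\begin{lemm}\label{lemm:key}
For every $\pe\in\mc M$ and $g\in\mb R^k$, we have $\pe[(g^Tz)^2]\le w(g)\,\nu(g)$.
\end{lemm}
\begin{proof}
Write $f=g^Tz$, $w=w(g)$, and $\nu=\nu(g)$. By Lemma \ref{lemm:cond}, $\pe[s(\nu\pm f)]\ge0$ for every slack $s$. By \eqref{eq:farkas}, both $w-f$ and $w+f$ are sums of slacks. Therefore
\[
0\le\pe[(w-f)(\nu+f)]+\pe[(w+f)(\nu-f)]=2w\nu-2\pe[f^2].\qedhere
\]
\end{proof}

In a random direction, $w(g)$ can be as large as $\sqrt k\,\rho$. There are few conditional points, however, so $\nu(g)$ is much smaller. Put
\[
\Gamma:=\ln\big(2(m+1)9^b\big)=O(b+\log m).
\]

\begin{theo}\label{theo:main}
Under Assumption \ref{assu:main}, $\rho^2\le U\le\sqrt{8k\Gamma}\,\rho^2$. If $b=1$, then $U\le\sqrt{2k\ln(2m+2)}\,\rho^2$.
\end{theo}
\begin{proof}
Fix $\pe\in\mc M$. We first show that there is a set $\mc Y\subseteq z(\Omega)$, independent of $g$, with
\begin{equation}\label{eq:net}
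|\mc Y|\le(m+1)9^b\qquad\text{and}\qquad \nu(g)\le2\max_{y\in\mc Y}|g^Ty|\quad\forall g.
\end{equation}
Let $M_a=\pe[S_a]$ and $B_a(g)=\pe[S_a\,g^Tz]$. By Lemma \ref{lemm:cond}, $-\nu(g)M_a\preceq B_a(g)\preceq\nu(g)M_a$. Hence $B_a(g)$ vanishes on the kernel of $M_a$. Let $R_a$ be the pseudoinverse of $M_a^{1/2}$. Then $\nu(g)$ is the largest spectral norm of the matrices $R_aB_a(g)R_a$.

The unit sphere of the range of $M_a$ has a $1/4$-net with at most $9^b$ points. The spectral norm of a symmetric operator on this space is at most twice the largest absolute value of its quadratic form on the net. For a net point $u$, the slack $s=(R_au)^TS_a(R_au)$ has $\pe[s]=1$ and $u^TR_aB_a(g)R_au=g^Tz(\omega_s)$. Collecting the points $z(\omega_s)$ over all nets proves \eqref{eq:net}.

Now let $g$ be a sign vector, so that $\mb E[gg^T]=I$ and $w(g)\le\sqrt k\,\rho$. Lemmas \ref{lemm:key} and \ref{lemm:select} give
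\[
\pe[\|z\|^2]=\mb E_g\,\pe[(g^Tz)^2]\le\sqrt k\,\rho\;\mb E_g\,\nu(g)\le\sqrt k\,\rho\cdot2\rho\sqrt{2\Gamma}.
\]
If $b=1$, there are at most $m+1$ conditional points. The net and the factor $2$ are then unnecessary.
\end{proof}

\begin{rema}[Relation to the oracle lower bound of \cite{BGKKLS}]
Let $K\subseteq\mb R^k$ be a projection of a polytope with $m$ inequalities. One linear program gives $\max_{z\in K}\|z\|$ within the factor $(2k\ln(2m+2))^{1/4}$. Applying this to $K-K$ gives the diameter within a factor of the same order. There is no conflict with \cite{BGKKLS}, because an oracle does not reveal the slacks. Exploiting the small number of slacks in this way is in the spirit of information-theoretic lower bounds on extended formulations \cite{BM}.
\end{rema}

\subsection{A semidefinite reformulation of \eqref{prob:TSDRO}}\label{sec:reform}
The dual of \eqref{eq:moment} can be optimized jointly with $x$. Consider the problem
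\begin{subequations}\label{prob:SDP}
\begin{align}
\min\ &c^Tx+\epsilon\lambda+\frac1N\sum_{i\in[N]}q^Ty^i\\
\text{s.t. }&x\in\mc X,\quad y^i\in\mc K_y,\quad Wy^i\ge h(x)+T(x)\zeta^i\quad\forall i\in[N],\\
&\begin{pmatrix}H&D^TT(x)\\T(x)^TD&\lambda I\end{pmatrix}\succeq0,\label{eq:lmi}\\
&\lambda-\bar\omega^TH\bar\omega\equiv\sum_{a,a'=0}^m\langle\Lambda_{aa'},S_a(\omega)\otimes S_{a'}(\omega)\rangle,\qquad\Lambda_{aa'}\succeq0.\label{eq:identity}
\end{align}
\end{subequations}
The variables are $x$, $\lambda$, the vectors $y^i$, the symmetric matrix $H$, and the matrices $\Lambda_{aa'}$. The identity \eqref{eq:identity} equates the coefficients of two quadratic polynomials in $\omega$, so it is a linear system. Thus \eqref{prob:SDP} has polynomial size and no integer variables beyond those of $\mc X$. Let $\hat L(x)$ be the infimum of the values of $\lambda$ that are feasible in \eqref{eq:lmi}--\eqref{eq:identity}.

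\begin{theo}\label{theo:reform}
Under Assumption \ref{assu:main}, $L_2(x)\le\hat L(x)\le\sqrt U$ for every $x$, where $U$ is defined with $z=T(x)^TD\bar\omega$. Consequently, \eqref{prob:SDP} minimizes $c^Tx+\hat v(x)$ for an $\alpha$-approximation $\hat v$ with
\[
\alpha=(8k\Gamma)^{1/4}=O\big((k(b+\log m))^{1/4}\big).
\]
\end{theo}
\begin{proof}
Let $(\lambda,H,\Lambda)$ be feasible and let $\omega\in\Omega$. Then \eqref{eq:identity} gives $\bar\omega^TH\bar\omega\le\lambda$, and \eqref{eq:lmi} gives $\|z(\omega)\|^2\le\lambda\,\bar\omega^TH\bar\omega\le\lambda^2$. Hence $\lambda\ge L_2(x)$.

For the upper bound, suppose first that $U=0$. Then $T(x)^TD=0$ because $\Omega$ has an interior point, and $\lambda=0$ is feasible. Otherwise, take
\[
\lambda=\sqrt U,\qquad H=D^TT(x)T(x)^TD/\lambda.
\]
Constraint \eqref{eq:lmi} holds by the Schur complement, and $\sup_{\pe\in\mc M}\pe[\bar\omega^TH\bar\omega]=\lambda$. Evaluation at a strictly feasible $\omega$ is a Slater point of \eqref{eq:moment}. The dual optimum is therefore attained without a gap, which is exactly \eqref{eq:identity}.

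Finally, set $\hat v(x)=\frac1N\sum_iZ(x,\zeta^i)+\epsilon\hat L(x)$. Then \eqref{eq:sandwich} follows from Proposition \ref{prop:known} and Theorem \ref{theo:main}.
\end{proof}

\subsection{Products of more constraints}\label{sec:hier}
In this subsection $b=1$, and we write $s_0=1,s_1,\dots,s_m$ for the functions $S_a$. For an integer $\tau\ge1$, let $\mc M_\tau$ be the set of linear functionals on polynomials of degree at most $\tau+1$ that have $\pe[1]=1$ and are nonnegative on every product of at most $\tau+1$ of the $s_i$. Set $U_\tau:=\sup_{\pe\in\mc M_\tau}\pe[\|z\|^2]$. This is a linear program of size $m^{O(\tau)}$, and $U_1=U$.

The proof below conditions repeatedly and tracks a potential, as in \cite{BRS,BH}. The new ingredient is that the Farkas multipliers of a random direction select the slack to condition on.

\begin{theo}\label{theo:hier}
For $b=1$ and every $\tau\ge1$,
\[
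\rho^2\le U_\tau\le\Big(1+\sqrt{8k\ln(m+1)/\tau}\Big)\rho^2.
\]
\end{theo}
\begin{proof}
The lower bound holds as before. If $\rho=0$, then $z\equiv0$, so assume $\rho>0$. Fix $\pe\in\mc M_\tau$ with $V:=\pe[\|z\|^2]\ge\rho^2$.

We first dispose of null products. By \eqref{eq:farkas}, there is a constant $C$ such that each $C-s_i$ is a sum of slacks. Hence $0\le\pe[\sigma s_i]\le C\pe[\sigma]$ for every product $\sigma$ of at most $\tau$ slacks. The $s_i$ span the affine functions because $\Omega$ is bounded. By induction, if a product $\sigma$ of $j$ slacks has $\pe[\sigma]=0$, then $\pe[\sigma f]=0$ whenever $\deg f\le\tau+1-j$. Such products can be omitted from all sums below.

For a product $\sigma$ of $j\le\tau$ slacks with $\pe[\sigma]>0$, put
\[
\pe_\sigma[f]=\pe[\sigma f]/\pe[\sigma],\qquad z_\sigma=\pe_\sigma[z].
\]
Since $\pe_\sigma[s_i]\ge0$ for all $i$, the point $\pe_\sigma[\omega]$ lies in $\Omega$. Thus $\|z_\sigma\|\le\rho$.

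Now let $j\le\tau-1$. For each $g\in\{\pm1\}^k$, statement \eqref{eq:farkas} gives multipliers $\lambda_i(g)\ge0$ with
\begin{equation}\label{eq:step}
1-\frac{g^T(z-z_\sigma)}{2\sqrt k\,\rho}\equiv\sum_{i=0}^m\lambda_i(g)\,s_i.
\end{equation}
Applying $\pe_\sigma$ shows that $\sum_i\lambda_i(g)\pe_\sigma[s_i]=1$. We can therefore draw a sign vector $g$, draw an index $i$ with probability $\lambda_i(g)\pe_\sigma[s_i]$, and set $\sigma'=\sigma s_i$.

This random step has two properties. First, the left side of \eqref{eq:step} averages to $1$ over $g$. Hence
\begin{equation}\label{eq:martingale}
\mb E\big[\pe_{\sigma'}[f]\big]=\pe_\sigma[f]\qquad\text{whenever }\deg f\le\tau-j.
\end{equation}
Second, multiply \eqref{eq:step} by $g^T(z-z_\sigma)$, apply $\pe_\sigma$, and average over $g$. With $t_\sigma:=\pe_\sigma[\|z\|^2]-\|z_\sigma\|^2$, this gives
\[
\mb E[g^T(z_{\sigma'}-z_\sigma)]=-\frac{t_\sigma}{2\sqrt k\,\rho}.
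\]
Lemma \ref{lemm:select} now yields
\begin{equation}\label{eq:progress}
t_\sigma^2\le8k\rho^2\ln(m+1)\;\mb E\|z_{\sigma'}-z_\sigma\|^2.
\end{equation}

Start from $\sigma_0=1$ and take $\tau$ steps. By \eqref{eq:martingale}, the sequence $z_{\sigma_j}$ is a martingale. Its norm is at most $\rho$, so its expected squared increments sum to at most $\rho^2$. Again by \eqref{eq:martingale}, for $j\le\tau-1$ we have
\[
\mb E[t_{\sigma_j}]=V-\mb E\|z_{\sigma_j}\|^2\ge V-\rho^2.
\]
Summing \eqref{eq:progress} over the steps and using Jensen's inequality gives $\tau(V-\rho^2)^2\le8k\rho^4\ln(m+1)$.
\end{proof}

To use this level in \eqref{prob:SDP}, replace the right side of \eqref{eq:identity} by a nonnegative combination of products of at most $\tau+1$ slacks. The proof of Theorem \ref{theo:reform}, with linear programming duality, then gives
\[
\alpha=\Big(1+\sqrt{8k\ln(m+1)/\tau}\Big)^{1/2}.
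\]
In particular, level $\lceil2k\ln(m+1)/\delta^2\rceil$ is a $(1+\delta)$-approximation.

\subsection{Norms between $l_1$ and $l_2$}\label{sec:lp}
For $1<p<2$, the $l_1$ model gives $\alpha=k^{1/p^*}$, and this exponent is optimal in the oracle model \cite{BGKKLS}. Applying Lemma \ref{lemm:key} to sparse directions improves it.

\begin{prop}\label{prop:lp}
For $1<p<2$, there is a conic reformulation of polynomial size with
$\alpha=O\big(\Gamma^{1/p^*}k^{1/p^*-2/(p^*)^3}\big)$.
\end{prop}
\begin{proof}
Write $\ell=p^*>2$ and $R=L_p(x)$, and assume $R>0$. Throughout, $C$ denotes an absolute constant. Let $g$ have independent symmetric entries in $\{0,\pm1\}$, each nonzero with probability $\theta=k^{2/\ell-1}$.

For $y\in z(\Omega)$, the terms of $g^Ty$ are bounded by $R$, and their total variance is $\theta\|y\|^2\le R^2$. Hence $\mb E\exp(\pm g^Ty/R)\le e$. A union bound over the set $\mc Y$ of \eqref{eq:net} gives $\mb E[\nu(g)^2]\le C\Gamma^2R^2$. Also $w(g)\le R\|g\|_p$, and $\theta k\ge1$, so $\mb E[w(g)^2]\le CR^2(\theta k)^{2/p}$.

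Lemma \ref{lemm:key} and the Cauchy--Schwarz inequality give $\theta U\le C\Gamma R^2(\theta k)^{1/p}$. Equivalently,
\[
U\le\kappa^\ell R^2,\qquad\text{where }\kappa^\ell:=C\Gamma k^{1-2/\ell^2}.
\]
Consider the bound $\max\{\kappa L_1(x),\ \kappa^{1-\ell/2}\hat L(x)\}$, which has a conic representation of polynomial size. It is at least $R$, because $\|z\|_\ell\le\|z\|_\infty^{1-2/\ell}\|z\|^{2/\ell}$. It is at most $\kappa R$, because $L_1(x)\le R$ and $\hat L(x)\le\sqrt U$.
\end{proof}

\subsection{Counter-example for conic supports}\label{sec:orthant}
An example in \cite{BFK} shows that Proposition \ref{prop:known} does not carry over to supports that are convex cones. Our guarantee does not carry over either.

\begin{prop}\label{prop:orthant}
For $\Xi=\mb R^k_+$, $p=2$, and any $\delta>0$, computing a $k^{1/2-\delta}$-approximation of $v_\epsilon$ is NP-hard.
\end{prop}
\begin{proof}
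Let $A$ be the adjacency matrix of a graph on $k$ vertices. Take $N=1$, $\zeta^1=0$, and
\[
Z(\xi)=\min\{\mathbf 1^Ty: y\ge0,\ y\ge(I-A)\xi\}.
\]
Since $Z$ is positively homogeneous,
\[
v_\epsilon=\epsilon\max_{\xi\ge0,\,\|\xi\|=1}Z(\xi)=\epsilon\max_{\pi\in[0,1]^k}\|((I-A)\pi)_+\|.
\]
Every entry of $(I-A)\pi$ is at most $1$. Two adjacent vertices $i$ and $j$ cannot both have positive entries, since that requires $\pi_i>\pi_j$ and $\pi_j>\pi_i$. The indicator of an independent set gives the entry $1$ on that set. So $(v_\epsilon/\epsilon)^2$ is the independence number, which is NP-hard to approximate within $k^{1-2\delta}$ \cite{Zuc}.
\end{proof}

\section{Algorithm}\label{sec:algo}
We now turn Theorem \ref{theo:main} into a separation routine. It takes the place of the nonconvex subproblem in cutting-plane methods such as those of \cite{DMM,BFK}. In this section the recourse is linear, $\mc X$ is compact, and the order $r\in[1,\infty]$ is arbitrary. Set
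\[
\alpha_1:=\big(8k\ln(8k(m+2))\big)^{1/4}.
\]

\begin{lemm}\label{lemm:round}
Let $\Omega'$ be a nonempty polytope with at most $m+1$ inequalities, and let $z$ be affine. A randomized algorithm that solves $O(k)$ linear programs in expectation returns $\hat\omega\in\Omega'$ with $\alpha_1\|z(\hat\omega)\|\ge\max_{\omega\in\Omega'}\|z(\omega)\|$.
\end{lemm}
\begin{proof}
Lemmas \ref{lemm:cond} and \ref{lemm:key} use only compactness and \eqref{eq:farkas}, so they apply to $\Omega'$. Solve the linear program \eqref{eq:moment} for $\Omega'$ to obtain an optimal $\pe$ and the value $U$. Assume $U>0$, since otherwise any point will do. Compute the at most $m+2$ conditional points, and let $\rho_1$ be the largest value of $\|z\|$ among them. Then draw a sign vector $g$ and compute a point $\omega_g$ attaining $w(g)$.

The random variable $\pe[(g^Tz)^2]$ has mean $U$ and is at most $w(g)^2\le kU$. It is therefore at least $U/2$ with probability at least $1/(2k)$. By Hoeffding's inequality, $\nu(g)>\rho_1\sqrt{2\ln(8k(m+2))}$ has probability at most $1/(4k)$. So with probability at least $1/(4k)$, Lemma \ref{lemm:key} gives
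\[
U/2\le\sqrt k\,\|z(\omega_g)\|\cdot\rho_1\sqrt{2\ln(8k(m+2))}.
\]
In that event, $\omega_g$ or one of the conditional points satisfies $\alpha_1^2\|z\|^2\ge U$. This condition can be checked, so we redraw $g$ until it holds.
\end{proof}

For $\Pi'\subseteq\Pi$, define the master objective at the enlarged radius,
\[
f_{\Pi'}(x):=c^Tx+\sup_{\mb P\in\mc P^r_{2\alpha_1\epsilon}}\mb E_{\mb P}\Big[\max_{\pi\in\Pi'}\pi^T(h(x)+T(x)\tilde\xi)\Big].
\]
For finite $\Pi'$, the loss is a maximum of finitely many affine functions of $\xi$. Then $f_{\Pi'}$ has an explicit convex representation \cite{EK,KENS}.

\begin{algorithm}[t]
\caption{Cutting-plane algorithm with linear programming separation}\label{algo}
\begin{algorithmic}[1]
\Require tolerance $\eta>0$; a nonempty finite set $\Pi'\subseteq\Pi$
\Loop
\State $\hat x\gets$ a minimizer of $f_{\Pi'}$ over $\mc X$; $\Pi^+\gets\Pi'$
\For{$i\in[N]$}
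\State $a_i(\pi)\gets\pi^T(h(\hat x)+T(\hat x)\zeta^i)$; add a maximizer $\pi^i$ of $a_i$ over $\Pi$ to $\Pi^+$
\For{$j=0,1,\dots$ up to the first $j$ with $\Pi_{ij}=\Pi$}
\State $\Pi_{ij}\gets\{\pi\in\Pi: a_i(\pi)\ge a_i(\pi^i)-2^j\eta\}$
\State add to $\Pi^+$ the point $\pi^{ij}$ given by Lemma \ref{lemm:round} for $\Pi_{ij}$ and $z(\pi)=T(\hat x)^T\pi$
\EndFor
\EndFor
\If{$f_{\Pi^+}(\hat x)\le f_{\Pi'}(\hat x)+\eta$} \Return $\hat x$
\EndIf
\State $\Pi'\gets\Pi^+$
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{theo}\label{theo:algo}
Algorithm \ref{algo} stops after finitely many iterations. Its output satisfies
\[
c^T\hat x+v^r_\epsilon(\hat x)\le\min_{x\in\mc X}\big\{c^Tx+v^r_{2\alpha_1\epsilon}(x)\big\}+2\eta.
\]
In each iteration, $\Pi^+$ is constructed in expected time polynomial in the encoding length of the data and $\hat x$, and in $\log(1/\eta)$.
\end{theo}
\begin{proof}
The number of slices $\Pi_{ij}$ is logarithmic in the range of $a_i/\eta$. The running time therefore follows from Lemma \ref{lemm:round}.

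We claim that in every iteration
\begin{equation}\label{eq:cut}
f_{\Pi^+}(\hat x)\ge c^T\hat x+v^r_\epsilon(\hat x)-\eta.
\end{equation}
Fix $i$ and $\xi$, let $t=\|\xi-\zeta^i\|$, and let $\pi$ attain $Z(\hat x,\xi)$. Then $Z(\hat x,\xi)\le a_i(\pi)+t\|z(\pi)\|$. Put $\Delta=a_i(\pi^i)-a_i(\pi)$, and let $j$ be the first index with $\pi\in\Pi_{ij}$. Since $2^j\eta\le2\Delta+\eta$, we have
\[
a_i(\pi^{ij})\ge a_i(\pi^i)-2\Delta-\eta,\qquad\alpha_1\|z(\pi^{ij})\|\ge\|z(\pi)\|.
\]
The average of $a_i+2\alpha_1t\|z\|$ over the two points $\pi^i$ and $\pi^{ij}$ is thus at least $a_i(\pi)+t\|z(\pi)\|-\eta$.

Let $\pi'$ be the first maximizer of $a_i+2\alpha_1t\|z\|$ in the finite set $\Pi^+$. Set $\xi'=\zeta^i+2\alpha_1t\,z(\pi')/\|z(\pi')\|$, or $\xi'=\zeta^i$ if $z(\pi')=0$. Then
\[
\|\xi'-\zeta^i\|\le2\alpha_1\|\xi-\zeta^i\|,\qquad\pi'^T(h(\hat x)+T(\hat x)\xi')\ge Z(\hat x,\xi)-\eta.
\]
Apply the measurable map $(i,\xi)\mapsto\xi'$ to an optimal coupling of the empirical distribution with any $\mb P\in\mc P^r_\epsilon$. The image lies in $\mc P^r_{2\alpha_1\epsilon}$, which proves \eqref{eq:cut}.

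At termination, $f_{\Pi^+}(\hat x)\le\min_{\mc X}f_{\Pi'}+\eta\le\min_{\mc X}f_\Pi+\eta$. Together with \eqref{eq:cut}, this is the stated guarantee.

It remains to show termination. All functions $f_{\Pi'}$ share a Lipschitz constant $C$ on $\mc X$. The master values $\varphi_l$ at the iterates $x^l$ are nondecreasing and bounded. If the algorithm does not stop at iteration $l$, then $\varphi_{l'}>\varphi_l+\eta-C\|x^l-x^{l'}\|$ for all $l'>l$. This cannot hold along a convergent subsequence of the iterates.
\end{proof}

\begin{rema}
If $\mc X$ is a convex body, the ellipsoid method can choose the iterates, with cuts given by subgradients of $f_{\Pi^+}$. Each such function lies below $f_\Pi$ and satisfies \eqref{eq:cut}. The usual volume argument then gives the same guarantee after a polynomial number of iterations. For $r=\infty$ and $N=1$, the problem is two-stage robust linear optimization over a Euclidean ball, with arbitrary signs in $W$ and $T(x)$.
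\end{rema}

\section{Optimality of the exponent}\label{sec:lower}

\subsection{Tightness of the reformulation}
The following instance resembles those that defeat semidefinite relaxations of sparse principal component analysis \cite{KNV}.

\begin{example}\label{exam:gap}
Let $k$ be even. Let $\mc V\subseteq\mb R^k$ be a uniformly random subspace of dimension $k/2$, with orthogonal projector $P$. For an absolute constant $C$, two properties hold with high probability. By Kashin's theorem \cite{Kas}, $\|z\|\le C\|z\|_1/\sqrt k$ on $\mc V$. By concentration on the sphere, $|P_{ij}|\le\theta:=C\sqrt{\ln k/k}$ for all $i\ne j$.

The recourse cost $Z(\xi)=\min_{u\in\mc V^\perp}\|\xi-u\|_\infty$ is the support function of the projection onto $z$ of
\[
\Omega=\{(u,z): -u\le z\le u,\ \mathbf 1^Tu=1,\ z\in\mc V\}.
\]
This set has $m=2k$ inequalities, and $\rho^2\le C^2/k$. With $\mu=1/(k+\theta k^2)$, define
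\[
\pe[u]=\mathbf 1/k,\quad\pe[z]=0,\quad\pe[uu^T]=\mu(I+\theta\mathbf 1\mathbf 1^T),\quad\pe[zz^T]=\mu P,\quad\pe[uz^T]=0.
\]
This functional annihilates every product of a defining equation with an affine function. It is nonnegative on each $(u_i\pm z_i)(u_j\pm z_j)$, so it lies in $\mc M$.

Its moment matrix is also positive semidefinite, because the covariance of $u$ is $\mu(I-\mathbf 1\mathbf 1^T/k)$. Applying $\pe$ to \eqref{eq:lmi}--\eqref{eq:identity} therefore gives
\[
\hat L^2\ge\pe[\|z\|^2]=\frac1{2(1+\theta k)}.
\]
Hence $\hat L/\rho$ is at least a constant times $(k/\log k)^{1/4}$.
\end{example}

\subsection{A lower bound for all algorithms}
The randomized exponential time hypothesis (rETH) asserts that, for some $c_0>0$, no bounded-error algorithm decides 3SAT in time $2^{c_0n}$, where $n$ is the number of variables. By the sparsification lemma \cite{IPZ}, it rules out time $2^{n_0^{2/3}}$ for formulas of length $n_0$.

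We use Dinur's quasi-linear PCP theorem \cite{Din}. It provides a constant $\gamma>0$ and a polynomial-time map from formulas of length $n_0$ to 3-CNF formulas with $n=n_0\,\mathrm{polylog}(n_0)$ variables. The map preserves satisfiability. If the input is unsatisfiable, every assignment violates at least a $\gamma$ fraction of the output clauses.

Our reduction combines randomly sampled tests, as in \cite{Zuc}, with blocks of size $\sqrt n$, as in \cite{AIM}. Polynomial fingerprints tie the tests together.

\begin{theo}\label{theo:hard}
Assume rETH, and let $\delta,C>0$. No randomized polynomial-time algorithm computes a $k^{1/4-\delta}(\ln m)^C$-approximation of $v_\epsilon$ on all instances. This holds even for linear recourse, one sample, and a fixed first-stage decision.
\end{theo}
\begin{proof}
Take $h=0$ and $\zeta^1=0$, so that $v_\epsilon=\epsilon\rho$ with $\rho=\max_{\pi\in\Pi}\|T^T\pi\|$. Start from a formula produced by Dinur's map. After padding, $n=d^2$, and we split the variables into $d$ blocks of size $d$. Fix an integer $E>(C+1)/(2\delta)$ and put
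\[
M=n^E,\qquad t=\lceil\gamma^{-1}\ln M\rceil,\qquad\beta=3td,\qquad k=M^2.
\]

\emph{Random choices.} Draw $M$ independent \emph{tests}, each consisting of $t$ independent uniformly random clauses. A \emph{view} of a test is an assignment to all blocks that its clauses meet, subject to satisfying those clauses. We encode the views of each test as distinct strings in $\{0,1\}^\beta$. Also draw a uniformly random map $\chi:\{0,1\}^\beta\to\{\pm1\}^M$. With probability $1-o(1)$, the following two properties hold.
\begin{itemize}
\item[(P1)] If the formula is unsatisfiable, every assignment passes fewer than $n$ tests.
\item[(P2)] $\|\sum_{\sigma\in A}\chi(\sigma)\|^2\le4(\beta+2)M^2$ for every $A\subseteq\{0,1\}^\beta$ with $|A|\le M$.
\end{itemize}
For (P1), a fixed assignment passes each test with probability at most $(1-\gamma)^t\le1/M$. The failure probability is thus at most $2^n\binom MnM^{-n}\le2^n/n!$.

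For (P2), fix $A$. The $M$ coordinates of the sum are independent, and each coordinate $X$ satisfies $\mb E\exp(X^2/(4M))\le\sqrt2$. So $A$ violates (P2) with probability at most $2^{M/2}e^{-(\beta+2)M}$. There are at most $2^{(\beta+1)M}$ such sets, and a union bound applies.

\emph{The polytope.} Choose a prime $Q$ with $M^4n<Q\le2M^4n$. Read an assignment to one block as a polynomial over $\mb F_Q$ of degree less than $d$ with $0/1$ coefficients. Its \emph{fingerprint} at $\theta\in\mb F_Q$ is its value there. A view is \emph{compatible} with $(\theta,f)\in\mb F_Q\times\mb F_Q^d$ if each block $j$ that it assigns has fingerprint $f_j$ at $\theta$.

The vector $\pi$ consists of the following nonnegative variables:
\begin{itemize}
\item $\mu_\ell(\sigma)$ for each test $\ell$ and each of its views $\sigma$;
\item $u(\theta,f)$ for each pair $(\theta,f)$;
\item $y_\ell(\theta,f,\sigma)$ for each view $\sigma$ of test $\ell$ that is compatible with $(\theta,f)$.
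\end{itemize}
For all values of the free indices, they satisfy
\begin{equation}\label{eq:hardLP}
\sum_fu(\theta,f)\le1,\qquad\sum_\sigma y_\ell(\theta,f,\sigma)\le u(\theta,f),\qquad\mu_\ell(\sigma)\le\sum_fy_\ell(\theta,f,\sigma).
\end{equation}
This defines a nonempty polytope $\Pi=\{\pi\ge0:W^T\pi\le q\}$ of size $2^{O(\sqrt n\log n)}$. Define $T^T\pi=(z_1,\dots,z_M)\in\mb R^k$ by
\[
z_\ell=\sum_\sigma\mu_\ell(\sigma)\chi(\sigma).
\]

\emph{Satisfiable formulas.} A satisfying assignment determines one view for each test and one fingerprint vector for each $\theta$. Their indicators satisfy \eqref{eq:hardLP} and give $T^T\pi\in\{\pm1\}^k$. Hence $\rho\ge M$.

\emph{Unsatisfiable formulas.} Fix $\pi\in\Pi$. Call a view $\sigma$ of test $\ell$ \emph{heavy} if $\mu_\ell(\sigma)>1/M$, and let $\eta_\ell$ be the total weight of the heavy views of test $\ell$. Each $\mu_\ell$ has mass at most $1$, so there are at most $M^2$ heavy views in all.

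The heavy views assign at most $M^2$ different values to each block. Two different values have equal fingerprints for fewer than $d$ choices of $\theta$. Since $d\cdot M^4\cdot d<Q$, some $\theta$ separates these values in every block. Fix such a $\theta$.

For each $f$, define a full assignment as follows. Give block $j$ the unique value with fingerprint $f_j$ that occurs there in a heavy view, or any value if there is none. Every heavy view compatible with $(\theta,f)$ is a restriction of this assignment, so the assignment passes that view's test. By (P1), fewer than $n$ tests have a heavy view compatible with $(\theta,f)$. Therefore \eqref{eq:hardLP} gives
\[
\sum_\ell\eta_\ell\le\sum_f\sum_\ell\sum_{\sigma\text{ heavy}}y_\ell(\theta,f,\sigma)\le n\sum_fu(\theta,f)\le n.
\]

The remaining part of $\mu_\ell$ has entries in $[0,1/M]$ and mass at most $1$. It is therefore a convex combination of vectors $\mathbf 1_A/M$ with $|A|\le M$. By (P2), $\|z_\ell\|\le\eta_\ell\sqrt M+2\sqrt{\beta+2}$. Since $\eta_\ell\le1$ and $\beta=O(\sqrt n\log n)$, for large $n$ we obtain
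\[
\|T^T\pi\|^2\le2Mn+8M(\beta+2)\le3Mn.
\]

\emph{Conclusion.} The values of $\rho$ in the two cases differ by a factor of at least $\sqrt{M/(3n)}$. For large $n$ we have $\ln m\le n$, and so
\[
k^{1/4-\delta}(\ln m)^C\le\sqrt M\,n^{C-2\delta E}<\sqrt{M/(3n)}.
\]
The approximation would thus decide satisfiability in time $2^{O(\sqrt n\log n)}=2^{\sqrt{n_0}\,\mathrm{polylog}(n_0)}$. This contradicts rETH.
\end{proof}

\begin{rema}
The hard instances have $\ln m\le k^{\delta'}$ for an arbitrarily small $\delta'>0$, but $m$ is not polynomial in $k$. Theorem \ref{theo:hard} therefore shows that $1/4$ is the best exponent among guarantees of the form $k^a\,\mathrm{polylog}(m)$. For $m=O(k)$, we have shown tightness only for our reformulation.
\end{rema}

\section{Conclusion}\label{sec:conclusion}
For two-stage problems with linear or second-order cone recourse and unconstrained support, the Euclidean Wasserstein model becomes tractable once the radius is enlarged by $k^{1/4}$, up to a logarithmic factor. This is the square root of the loss incurred by the $l_1$ model or by any oracle method, and the exponent is optimal under rETH. The proof rests on one inequality, which bounds a relaxed second moment by a support function times a maximum over few conditional points. For linear recourse, the same idea gives a condition-free convergence rate for the reformulation-linearization hierarchy and a separation routine for balls of every order.

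We do not know whether the exponent in Proposition \ref{prop:lp} is optimal. Our bound also gives no improvement when the recourse has semidefinite blocks of order $k$ or more, a case that includes the injective norm of a three-way tensor.

\appendix
\section{Proof of Lemma \ref{lemm:select}}\label{app}
\begin{proof}
For $t\in\mb R$, put $X_j=t\,g^Ty_j-t^2\|y_j\|^2/2$. Since $\cosh u\le e^{u^2/2}$, we have $\mb E\,e^{X_j}\le1$ for each fixed $j$. By Jensen's inequality,
\[
\mb E[X_i]\le\ln\mb E\,e^{X_i}\le\ln\sum_{j\in[J]}\mb E\,e^{X_j}\le\ln J.
\]
Optimizing over $t$ proves the first claim. For the second, apply the first to the $2J$ vectors $\pm y_j$, with $i$ the index that maximizes the inner product with $g$.
\end{proof}

\end{document}
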